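\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Oint}{\mathcal{O}^{\mathrm{int}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[]{Prime factors of tensor products for Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that tensor products of irreducible integrable highest weight modules factor uniquely over every indecomposable Kac-Moody algebra, symmetrizable or not. The proof rests on an analogue of Euclid's lemma: outside an explicit family, which is exactly the set of exceptions, such a module divides a product of others only if it is a twist of one of them. For simply laced algebras, and for almost all highest weights in every other type, this remains true for products of arbitrary irreducible modules in category $\cO$. The non-symmetrizable case builds on recent work of Chen, Su and Yang, from which we derive the Weyl-Kac formula for irreducible modules.
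\end{abstract}
\maketitle

\section{Introduction}
All Lie algebras and modules are over $\C$.

\subsection{}
Let $\g$ be a Kac-Moody algebra with generalized Cartan matrix $A=(A_{pq})_{p,q\in I}$, where $A_{pq}=\langle\alpha_q,\alpha_p^\vee\rangle$. Let $\Oint$ be the category of integrable modules in $\cO$. A \emph{twist} of a module is its tensor product with a one dimensional module. The following theorem is due to Rajan \cite{rajan} for finite dimensional $\g$, and to Venkatesh and Viswanath \cite{vv} in general.

\begin{theorem}\label{old}
Assume that $\g$ is indecomposable and symmetrizable. If $V_1\otimes\cdots\otimes V_n\cong W_1\otimes\cdots\otimes W_n$, with all factors irreducible in $\Oint$, then after reordering each $W_r$ is a twist of $V_r$.
\end{theorem}

There are later versions for symmetrizable Borcherds-Kac-Moody algebras \cite{rv}, for parabolic Verma modules over symmetrizable algebras \cite{rsvv}, and for Lie superalgebras \cite{dp}. In each of them, every factor on both sides has an explicit character formula.

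We go beyond theorem \ref{old} in three ways: (i) $\g$ need not be symmetrizable, (ii) one side may contain an arbitrary module, and (iii) under the hypotheses given below, the irreducible factors need not be integrable.

The \emph{labels} of a weight $\lambda$ are the numbers $\lambda_p:=\langle\lambda+\rho,\alpha_p^\vee\rangle$. The set $P^+$ of dominant integral weights consists of the weights whose labels are positive integers.

\begin{definition}
For $\lambda\in P^+$, let $A_\lambda$ be the rational matrix $(A_{pq}\lambda_q/\lambda_p)$. We call $\lambda$ \emph{reflective} if $A_\lambda$ has integer entries. We call $\lambda$ \emph{generic} if the denominator of every nonzero off-diagonal entry of $A_\lambda$ has a prime factor $\geq 7$.
\end{definition}

Call $\g$ \emph{simply laced} if $A_{pq}\in\{0,-1\}$ for $p\ne q$. If such a $\g$ is indecomposable, then $\lambda$ is reflective exactly when all its labels are equal. For any $\g$, the generic weights have density one when counted by their labels. Indeed, a non-generic $\lambda$ has adjacent vertices $p,q$ such that the part of $\lambda_p$ prime to $30$ divides $A_{pq}\lambda_q$. Our main theorem is the following.

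\begin{theorem}\label{main}
Let $\g$ be any indecomposable Kac-Moody algebra, and let $\lambda\in P^+$ be non-reflective. Suppose that
\begin{equation}\label{maineq}
L(\lambda)^{\otimes n}\otimes M\cong W_1\otimes\cdots\otimes W_m,
\end{equation}
where $M$ is any module in $\cO$ and the $W_r$ are irreducible modules in $\cO$. Then at least $n$ of the $W_r$ are twists of $L(\lambda)$, in each of the following cases:
\begin{enumerate}
\item[(a)] the $W_r$ are integrable;
\item[(b)] $\g$ is simply laced;
\item[(c)] $\lambda$ is generic.
\end{enumerate}
For every reflective $\lambda$ the conclusion fails already in case (a): there is $M\in\Oint$ with $L(\lambda)\otimes M\cong L(2\lambda+\rho)\otimes L(2\lambda+\rho)$.
\end{theorem}

From it we obtain the following unique factorization theorem.

\begin{theorem}\label{uf}
Let $\g$ be any indecomposable Kac-Moody algebra.
\begin{enumerate}
\item Theorem \ref{old} holds for $\g$, with no symmetrizability assumption.
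\item Let $\lambda\in P^+$ be non-reflective, and assume that $\g$ is simply laced or that $\lambda$ is generic. In a tensor product of arbitrary irreducible modules in $\cO$, the number of factors that are twists of $L(\lambda)$ depends only on the isomorphism class of the product.
\end{enumerate}
\end{theorem}

\begin{remark}
For finite dimensional $\g$, case (a) is close to Rajan's theorem \cite{rajan2} that irreducible characters become irreducible polynomials once generalized Weyl denominators are divided out; see also \cite{dz} for Schur polynomials. The interest of (a) is therefore in infinite type. Cases (b) and (c) appear to be new even for $\mathfrak{sl}_3$.
\end{remark}

\begin{remark}
Chen, Su and Yang \cite{csy} recently proved that the Serre relations define every Kac-Moody algebra, and that irreducible integrable highest weight modules are unitarizable. As they point out, unitarity does not identify the irreducible module with the maximal integrable one, whose character is known. We supply this step (proposition \ref{wk}) by adapting their Bochner argument. For symmetrizable $\g$ our results do not depend on the preprint \cite{csy}.
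\end{remark}

\begin{remark}
Non-integrable factors cannot be recovered in general, since a product of two Verma modules in general position depends only on the sum of the highest weights. In types $A$, $D$, $E$ of rank at least $2$, theorem \ref{uf}(2) and remark \ref{sharp} determine exactly which finite dimensional factors can be recovered. We expect theorem \ref{main} to hold with none of (a)--(c) assumed, but we have not proved this.
\end{remark}

\subsection{}
The method can be seen for $\g=\mathfrak{sl}_3$. If $\lambda$ has labels $(a,c)$, its normalized Weyl numerator is
$$(1-X^a)-Y^c(1-X^{a+c})+Y^{a+c}(X^a-X^{a+c}).$$
At $Y=0$ this has a simple zero at a primitive $a$-th root of unity $\zeta$. As $Y$ varies, the zero moves along a branch
$$X=\zeta\Big(1-\frac{1-\zeta^c}{a}\,Y^c+\cdots\Big).$$
If $a\nmid c$, both $a$ and $c$ can be read off from this expansion. A branch is a prime divisor, so a product vanishes on it only if one of its factors does. We may therefore compare $L(\lambda)$ with one module $W_r$ at a time, whereas the logarithms used in \cite{vv} treat all factors together. For this comparison, partial information about the character of $W_r$ is enough.

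Notation and quoted results are in \S\ref{prelim}. In \S\ref{three} we state two propositions and deduce the theorems from them. The propositions are proved in \S\ref{four}. A reader interested only in symmetrizable algebras may omit \S\ref{bochner}.

\section{Preliminaries}\label{prelim}

\subsection{}
Our general reference is \cite{kac}. We write $\g=\n_-\oplus\h\oplus\n$ for the triangular decomposition, and $W$ for the Weyl group, with sign character $\varepsilon$. Distinct vertices $p,q\in I$ are \emph{adjacent} if $A_{pq}\neq0$. The module $L(\mu)$ is a twist of $L(\lambda)$ exactly when $\mu$ and $\lambda$ have the same labels. We say that $\mu$ is \emph{dominant on} $J\subset I$ if $\mu_p\in\Z_{>0}$ for all $p\in J$.

Put $X_p:=e^{-\alpha_p}$ and $\mathcal A:=\C[[X_p:p\in I]]$. For \emph{every} $\mu\in\h^*$, define the normalized character and the numerator by
$$\chi_\mu:=e^{-\mu}\ch L(\mu),\qquad U_\mu:=\chi_\mu\prod_{\beta>0}(1-e^{-\beta})^{\mult\beta}.$$
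Both lie in $\mathcal A$, and $\chi_\mu=U_\mu/U_0$. For a series $f$ and $J\subset I$, let $f^J$ be the result of setting $X_p=0$ for all $p\notin J$.

\begin{lemma}\label{basic}
Let $\mu\in\h^*$ and $J\subset I$, and let $A_J$ be the corresponding submatrix of $A$.
\begin{enumerate}
\item[(a)] $U_\mu^J$ is the numerator of the irreducible $\g(A_J)$-module with labels $(\mu_p)_{p\in J}$. In particular, $U_\mu^{\{p\}}$ is $1-X_p^{\mu_p}$ if $\mu_p\in\Z_{>0}$, and is $1$ otherwise.
\item[(b)] If $A_J$ is of finite type, then $U_\mu\in\C[X_p:p\in J][[X_q:q\notin J]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak l$ be the Levi subalgebra attached to $J$, and grade everything by the multidegree in the variables outside $J$. A singular vector for $\mathfrak l$ in the degree zero part of $L(\mu)$ is singular for $\g$. So this part is irreducible over $\mathfrak l$, which gives (a).

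In (b), each graded piece of the Verma module $M(\mu)$ is a finite dimensional $\mathfrak l$-module tensored with a Verma module for $\mathfrak l$. Each graded piece of $L(\mu)$ thus has finite length, and its normalized character is a polynomial divided by $U_0^J$. Finally, $U_0/U_0^J$ lies in the stated ring, because each degree contains finitely many roots.
\end{proof}

\subsection{}\label{facts}
Let $x\mapsto x^*$ be the antilinear anti-involution of $\g$ that exchanges $e_p$ with $f_p$ and fixes the real form of $\h$. We take $\rho$ real. We quote four facts, valid for every $A$. For symmetrizable $A$ they are in \cite[\S\S 9.11, 10.4, 11.7]{kac}.
\begin{enumerate}
\item[(F1)] $\g$ is defined by the Chevalley-Serre relations \cite[theorem 1.1]{csy}.
\item[(F2)] For real $\lambda\in P^+$, the module $L(\lambda)$ has a positive definite Hermitian form for which $x^*$ is adjoint to $x$ \cite[proposition 4.2]{csy}.
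\item[(F3)] For real $\mu\in P^+$, the Hermitian form $\mu([x,y^*])$ on each positive root space is positive semidefinite. It is definite for $\mu=\rho$ \cite[corollary 5.2]{csy}.
\item[(F4)] For the algebra defined by the Chevalley-Serre relations and $\lambda\in P^+$, the character of the largest integrable quotient of $M(\lambda)$ is given by the Weyl-Kac formula (Kumar and Mathieu; see \cite[\S 8.3]{kumar}, \cite{mathieu}).
\end{enumerate}
Every irreducible module in $\Oint$ has a twist with real highest weight. So by (F2), tensor products of such modules are completely reducible.

\section{Proof of the main theorem}\label{three}

\subsection{}
Our first proposition is the Weyl-Kac formula in full generality.

\begin{proposition}\label{wk}
Over any Kac-Moody algebra, every integrable highest weight module is irreducible. Hence for $\lambda\in P^+$,
$$U_\lambda=\sum_{w\in W}\varepsilon(w)\,e^{w(\lambda+\rho)-(\lambda+\rho)}.$$
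\end{proposition}

As in \cite{rajan}, we use the first two terms of this sum with respect to a single variable. If $k\notin J$ and $\mu$ is dominant on $J\cup\{k\}$, then
\begin{equation}\label{two}
U_\mu^{J\cup\{k\}}\equiv U_\mu^J-X_k^{\mu_k}\,U^J_{\mu-\mu_k\alpha_k}\pmod{X_k^{\mu_k+1}}.
\end{equation}
To see this, note that the exponent of $X_k$ in the term of $w$ depends only on the coset $W_Jw$. Let $s_{p_1}\cdots s_{p_l}$ be a reduced word for the shortest element $w$ of the coset. Then $(\mu+\rho)-w(\mu+\rho)=\sum_t\mu_{p_t}s_{p_1}\cdots s_{p_{t-1}}\alpha_{p_t}$, and the roots in this sum are positive. If $l\geq1$ then $p_1=k$. If $l\geq 2$ then $p_2$ is adjacent to $k$, so the exponent exceeds $\mu_k$.

\subsection{}\label{branch}
Let $\g$ be indecomposable and $\lambda\in P^+$ non-reflective. Choose adjacent vertices $i,j$ with $\lambda_i\nmid A_{ij}\lambda_j$. In cases (b) and (c) we can, and do, arrange that $\lambda_i$ is the largest label of $\lambda$. Put
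$$a:=\lambda_i,\quad c:=\lambda_j,\quad b:=-A_{ij},\quad b':=-A_{ji},\quad X:=X_i,\quad Y:=X_j.$$
Let $\zeta$ be a primitive $a$-th root of unity. Then $\zeta^{bc}\neq1$.

By lemma \ref{basic}(b), each $U_\mu$ defines an element of the factorial ring
$$\mathcal B:=\C[[X-\zeta,\ X_p\ (p\neq i)]].$$
By lemma \ref{basic}(a) and the implicit function theorem, this element is either a unit or a unit times $X-\xi_\mu$. Here $\xi_\mu$ is a uniquely determined series in the $X_p$ $(p\neq i)$, with constant term $\zeta$.

We call $\xi:=\xi_\lambda$ the \emph{branch}, and we say that $f$ \emph{vanishes on} $\xi$ if $f|_{X=\xi}=0$. In that case $f^J$ vanishes on $\xi^J$ for every $J\ni i$. Equation \eqref{two} gives
\begin{equation}\label{first}
\xi^{\{i,j\}}=\zeta\Big(1-\frac{1-\zeta^{bc}}{a}\,Y^c+\cdots\Big).
\end{equation}
In particular $\xi\neq\zeta$.

\begin{proposition}\label{key}
Let $\mu\in\h^*$, and assume that (a) $\mu\in P^+$, or (b) $\g$ is simply laced, or (c) $\lambda$ is generic. If $U_\mu$ vanishes on $\xi$, then $\mu$ and $\lambda$ have the same labels.
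\end{proposition}

We now prove the theorems, granting propositions \ref{wk} and \ref{key}.

\begin{proof}[Proof of theorem \ref{main}]
Write $W_r=L(\mu^r)$ and $\chi_M:=e^{n\lambda-\sum\mu^r}\ch M$. Equation \eqref{maineq} says that $\chi_\lambda^n\chi_M=\prod_r\chi_{\mu^r}$. So $\chi_M\in\mathcal A$, and its coefficients are nonnegative and bounded by those of $\prod_r\chi_{\mu^r}$.

Fix a monomial in the variables other than $X$, and let $f(X)$ be its coefficient in $\chi_M$. By lemma \ref{basic}, $f$ is a rational function, and the corresponding coefficient of $\prod_r\chi_{\mu^r}$ is a polynomial divided by $(1-X)^m$. Hence
$$|f(t\zeta)|\leq f(t)=O\big((1-t)^{-m}\big)\qquad\text{as }t\to1^-.$$
So $f$ has a pole of order at most $m$ at $\zeta$. Thus $(X-\zeta)^m\chi_M\in\mathcal B$, and in $\mathcal B$ we have
$$U_\lambda^n\cdot U_0^{m-n}\cdot(X-\zeta)^m\chi_M=(X-\zeta)^m\prod_rU_{\mu^r}.$$
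Here $U_0$ is a unit, since $\zeta\neq1$. The prime $X-\xi$ does not divide $X-\zeta$, and it divides each $U_{\mu^r}$ at most once. It therefore divides at least $n$ of the $U_{\mu^r}$, and proposition \ref{key} gives the first assertion.

Now let $\lambda$ be reflective. Then $A':=A_\lambda$ is a generalized Cartan matrix; we mark the objects attached to it with a prime. For $\gamma=\sum\gamma_q\alpha'_q$, put $\tilde\gamma:=\sum\gamma_q\lambda_q\alpha_q$. Suppose that weights $\kappa$ of $\g$ and $\sigma$ of $\g(A')$ satisfy $\kappa_p=\lambda_p\sigma_p$ for all $p$. Then so do $\kappa-\tilde\gamma$ and $\sigma-\gamma$. The simple reflections of the two algebras therefore act compatibly, and for dominant integral $\sigma$ proposition \ref{wk} gives
\begin{equation}\label{scale}
U_\kappa=U'_\sigma\big|_{X'_p=X_p^{\lambda_p}}.
\end{equation}

Decompose $L'(\rho')\otimes L'(\rho')=\bigoplus_\gamma L'(2\rho'-\gamma)^{\oplus c_\gamma}$. By \eqref{scale},
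$$U_{2\lambda+\rho}^2=U_\lambda\sum_\gamma c_\gamma\, e^{-\tilde\gamma}\,U_{3\lambda+2\rho-\tilde\gamma}.$$
Put $M:=\bigoplus_\gamma L(3\lambda+2\rho-\tilde\gamma)^{\oplus c_\gamma}$. Then $L(\lambda)\otimes M$ and $L(2\lambda+\rho)^{\otimes2}$ have the same character. Both are completely reducible, so they are isomorphic.
\end{proof}

\begin{proof}[Proof of theorem \ref{uf}]
Given two isomorphic products, apply theorem \ref{main} in both directions, absorbing the twists and the remaining factors into $M$. This proves (2), and in (1) it matches the non-reflective factors.

After cancelling these, we are left with an equality between two products of equally many numerators $U_\lambda$, with every $\lambda$ reflective. We finish by the argument of \cite{vv}. By \eqref{scale}, $U_\lambda$ is the denominator of $\g(A_\lambda)$ in the variables $X_p^{\lambda_p}$. So $-\log U_\lambda$ has nonnegative coefficients, and each of its monomials involving all the variables is a multiple of $\prod_pX_p^{\lambda_p}$. That monomial itself occurs, because the sum of the simple roots of the indecomposable algebra $\g(A_\lambda)$ is a root. Hence a factor with $\sum_p\lambda_p$ minimal occurs on both sides. Cancel it and repeat.
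\end{proof}

\begin{remark}\label{sharp}
Let $\g$ be finite dimensional of rank at least $2$. Then the conclusion of theorem \ref{uf}(2) fails for every reflective $\lambda$. By \eqref{scale}, $U_\lambda=\prod_{\beta>0}(1-e^{-n_\beta\beta})$ for some positive integers $n_\beta$. Choose weights $\mu^\beta$ in general position subject to $\langle\mu^\beta+\rho,\beta^\vee\rangle=n_\beta$. Then $U_{\mu^\beta}=1-e^{-n_\beta\beta}$. So $\bigotimes_\beta L(\mu^\beta)$ has the same character as a product of $L(\lambda)$ with irreducible Verma modules. Since $\sum_\beta\mu^\beta$ is in general position, both products are direct sums of irreducible Verma modules, and they are isomorphic.
\end{remark}

\section{Proof of propositions \ref{wk} and \ref{key}}\label{four}

\subsection{}\label{bochner}
We begin with proposition \ref{wk}. The metric and the Bochner method are those that \cite{csy} applies to $H_2(\n,\C)$. We use them in degree one, with coefficients in $L(\lambda)$.

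Hermitian forms are linear in the first argument. The subscripts $+,0,-$ denote components in $\n,\h,\n_-$. Give $\n$ the inner product for which distinct root spaces are orthogonal and $(x|y)=\rho([x,y^*])$ on each root space. Let $\{u_r\}$ be an orthonormal basis of root vectors. For $x,y\in\n$ define $\nabla_xy\in\n$ by
$$(\nabla_xy\,|\,z)=(y\,|\,[x^*,z]_+)\qquad(z\in\n),$$
and write $\nabla_r:=\nabla_{u_r}$. For root vectors of matching weights, the right side is $\rho([y,[z^*,x]])$. So the Jacobi identity gives
\begin{equation}\label{torsion}
\nabla_xy-\nabla_yx=[x,y].
\end{equation}

\begin{lemma}\label{ricci}
For a positive root $\alpha$ and $x,y\in\g_\alpha$,
$$\sum_{r,s}(\nabla_ru_s|y)\,(x|\nabla_su_r)=(\alpha-2\rho)([x,y^*]).$$
\end{lemma}
\begin{proof}
We use the classical trace cocycle of a polarized space. Let $\pi:\g\to\n$ be the projection, and put $T_z:=\pi\circ\ad z|_{\n}$. For $z,z'\in\g$, the operator
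$$R(z,z'):=T_{[z,z']}-[T_z,T_{z'}]=\pi\ad z\,(1-\pi)\ad z'-\pi\ad z'\,(1-\pi)\ad z$$
on $\n$ has finite rank. The cyclic sum of $R([z,z'],z'')$ equals the cyclic sum of $-[R(z,z'),T_{z''}]$, which has trace zero. Thus
$$\psi(z,z'):=\tr R(z,z')-2\rho([z,z']_0)$$
is a $2$-cocycle on $\g$. We have $\psi(e_p,f_p)=2-2=0$. If $\alpha$ is not simple, $\g_\alpha$ is spanned by brackets $[e_p,z]$. The cocycle identity and induction on height then give $\psi(\g_\alpha,\g_{-\alpha})=0$.

Summing over $s$ first, the left side of the lemma becomes
$$\sum_{r,s}(u_s|[u_r^*,y]_+)\,([u_s^*,x]_+|u_r)=-\sum_r\big([x,[y^*,u_r]_-]\,\big|\,u_r\big).$$
On the other hand, $R(x,y^*)u=[x,[y^*,u]_-]+[x,[y^*,u]_0]$. The second summand has trace $\alpha([x,y^*])$. The total trace is $2\rho([x,y^*])$, since $\psi(x,y^*)=0$. The lemma follows.
\end{proof}

Let $E$ be an integrable highest weight module. After a twist, its highest weight $\lambda$ is real. Suppose that its maximal proper submodule $K$ is nonzero, and let $\mu$ be a maximal weight of $K$. Then $\mu\in P^+$.

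The contragredient dual $E^\vee$ contains $V:=K^\perp\cong L(\lambda)$, which we equip with the form of (F2). Choose $\phi\in E^\vee_\mu$ not in $V$. By the maximality of $\mu$, the vectors $v_r:=u_r\phi$ lie in $V$, and only finitely many of them are nonzero. Modify $\phi$ by an element of $V_\mu$ so as to minimize $\sum\|v_r\|^2$. Then $\sum_ru_r^*v_r=0$.

By \eqref{torsion}, $S_{rs}:=u_rv_s-(\nabla_ru_s)\phi\in V$ is symmetric in $r$ and $s$. Put $Z:=\sum_{r,s}(u_rv_s\,|\,(\nabla_su_r)\phi)$. Then
\begin{equation}\label{square}
0\leq\sum_{r,s}(S_{rs}|S_{sr})=\sum_{r,s}(u_rv_s|u_sv_r)-Z-\bar Z+\sum_{r,s}\big((\nabla_ru_s)\phi\,\big|\,(\nabla_su_r)\phi\big).
\end{equation}
Since $\sum u_s^*v_s=0$, the first sum on the right equals $\sum_{r,s}([u_s^*,u_r]v_s|v_r)$. We split the bracket into its three components. The component $[u_s^*,u_r]_+=\sum_t(u_r|\nabla_su_t)\,u_t$ contributes $Z$. The component $[u_s^*,u_r]_-=([u_r^*,u_s]_+)^*$ contributes $\bar Z$. The Cartan component contributes
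$$-\sum\nolimits'(\mu+\alpha)([u_r,u_s^*])\,(v_s|v_r),$$
where $\sum'$ runs over the pairs $u_r,u_s$ lying in a common root space $\g_\alpha$.

Expanding in the basis and using lemma \ref{ricci}, the last sum in \eqref{square} is $\sum'(\alpha-2\rho)([u_r,u_s^*])(v_s|v_r)$. By (F3), we obtain
$$0\leq-\sum\nolimits'(\mu+2\rho)([u_r,u_s^*])\,(v_s|v_r)\leq-2\sum_r\|v_r\|^2.$$
So $\n\phi=0$, that is, $\phi$ vanishes on $\n_-E$. But $\n_-E$ contains $E_\mu$, so $\phi=0$, a contradiction. Hence $E$ is irreducible. The formula for $U_\lambda$ now follows from (F1) and (F4). \qed

\subsection{}\label{casea}
From now on we use the notation of \S\ref{branch}. Case (a) of proposition \ref{key} is the case $J=I$ of the next lemma.

\begin{lemma}\label{dom}
Let $J$ be connected and contain $i$ and $j$. If $\mu$ is dominant on $J$ and $U_\mu^J$ vanishes on $\xi^J$, then $\mu_p=\lambda_p$ for all $p\in J$.
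\end{lemma}
\begin{proof}
First let $J=\{i,j\}$. Setting $Y=0$ shows that $a\mid\mu_i$. Suppose that also $a\mid b\mu_j$. The reflections $s_i$ and $s_j$ send a pair of labels $(x,y)$ to $(-x,y+b'x)$ and $(x+by,-y)$, so they preserve these two divisibilities. The terms of $w$ and $s_iw$ in $U_\mu^J$ then cancel at $X=\zeta$. This forces $\xi^J=\zeta$, contrary to \eqref{first}. Thus $\zeta^{b\mu_j}\neq1$. Comparing \eqref{first} with the same formula for $\mu$ gives $\mu_j=c$, and then $\mu_i=a$.

Now assume the lemma for $J$, and let $k\notin J$ be adjacent to a vertex of $J$. Let $\mu$ satisfy the hypotheses for $J\cup\{k\}$. Then $\mu$ and $\lambda$ have the same labels on $J$. Suppose that $\mu_k\neq\lambda_k$, and let $e$ be the smaller of the two. By \eqref{two},
\begin{equation}\label{diff}
U_\mu^{J\cup\{k\}}-U_\lambda^{J\cup\{k\}}\equiv\pm X_k^e\,U^J_{\lambda-e\alpha_k}\pmod{X_k^{e+1}}.
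\end{equation}
So $U^J_{\lambda-e\alpha_k}$ vanishes on $\xi^J$. But $\lambda-e\alpha_k$ is dominant on $J$, and its labels there are not those of $\lambda$. This contradicts the lemma for $J$.
\end{proof}

For the rest of the paper, $\mu\in\h^*$ is a weight such that $U_\mu$ vanishes on $\xi$. By lemma \ref{basic}(a), $\mu_i$ is a positive multiple of $a$. Both remaining cases use the following identity, in which $\partial=\partial/\partial X$.

\begin{lemma}\label{pole}
Let $i\in J$ and $j\notin J$, and suppose that $\xi^J=\zeta$. Let $F$ be the coefficient of $Y^c$ in $U_\mu^{J\cup\{j\}}$. Then at $X=\zeta$,
$$F\cdot\partial U_\lambda^J=-\,\partial U_\mu^J\cdot U^J_{\lambda-c\alpha_j}.$$
\end{lemma}
\begin{proof}
By \eqref{two}, $\xi^{J\cup\{j\}}\equiv\zeta+Y^c\,(U^J_{\lambda-c\alpha_j}/\partial U_\lambda^J)|_{X=\zeta}$ modulo $Y^{c+1}$. Substitute this into $U_\mu^{J\cup\{j\}}$ and take the coefficient of $Y^c$.
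\end{proof}

\subsection{}
We turn to case (b). Thus $\g$ is simply laced, $a$ is the largest label of $\lambda$, and $c<a$. Consider a shortest path from $i$ to another vertex, and number its vertices $i=1,2,\dots,n$. It is a diagram of type $A_n$. Write $[r]:=\{1,\dots,r\}$. Let $s$ be the least index with $\lambda_s<a$, or $s:=n+1$ if there is none. For $1\leq r<s$, the denominator identity gives
\begin{equation}\label{flat}
U_\lambda^{[r]}=\prod_{1\leq p\leq q\leq r}\big(1-(X_p\cdots X_q)^a\big),\qquad\text{so that}\quad\xi^{[r]}=\zeta.
\end{equation}

\begin{lemma}\label{nonzero}
Let $\kappa$ be dominant on $[r]$, and let $t\leq r$ be the least index with $\kappa_t\neq\lambda_t$. If $t\geq s$ or $a\nmid\kappa_t$, then $U_\kappa^{[r]}$ does not vanish on $\xi^{[r]}$.
\end{lemma}
\begin{proof}
We may take $r=t$, and we use induction on $t$. For $t=1$ the claim is that $1-\zeta^{\kappa_1}\neq0$, which holds because $s\geq2$. Let $t\geq2$, and suppose that $U_\kappa^{[t]}$ vanishes on $\xi^{[t]}$. If $t<s$, put $e:=\kappa_t$ and use \eqref{two} and \eqref{flat}. If $t\geq s$, put $e:=\min(\kappa_t,\lambda_t)$ and use \eqref{diff}. Either way, $U^{[t-1]}_{\lambda-e\alpha_t}$ vanishes on $\xi^{[t-1]}$.

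The weight $\lambda-e\alpha_t$ first differs from $\lambda$ at $t-1$, where its label is $\lambda_{t-1}+e$. If $t-1<s$, this label is $a+e$, and $a\nmid e$. So we contradict the induction hypothesis.
\end{proof}

\begin{lemma}\label{typeA}
Let $\nu$ be dominant on $[n-1]$ but not on $[n]$. Then either $U_\nu^{[n]}=U_\nu^{[n-1]}$, or there are $t\in[n-1]$ and integers $d\geq1$ and $0<e<\nu_t$ such that
\begin{equation}\label{rad}
U_\nu^{[n]}\equiv U_\nu^{[n-1]}-d\,(X_t\cdots X_n)^e\,U_\kappa^{[n-1]}\pmod{X_n^{e+1}}.
\end{equation}
Here $\kappa:=\nu-e(\alpha_t+\cdots+\alpha_n)$ is dominant on $[n-1]$. For $n=2$, \eqref{rad} is an equality.
\end{lemma}
\begin{proof}
We work in $\mathfrak{sl}_{n+1}$ and write $\nu+\rho=(z_1,\dots,z_{n+1})$. The parabolic Verma module $N:=M(\nu)/\sum_{p<n}M(s_p\cdot\nu)$ has numerator $U_\nu^{[n-1]}$.

Let $L(\nu')$ be a composition factor of $N$ with $\nu'\neq\nu$. Then $\nu'+\rho$ is a permutation of $(z_1,\dots,z_{n+1})$ whose first $n$ entries decrease by positive integers. It is determined by its last entry $z_q$. The difference $z_q-z_{n+1}$ is the coefficient of $\alpha_n$ in $\nu-\nu'$, and is a positive integer.

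If there is no such factor, the first alternative holds. Otherwise the $z_p$ are distinct and differ by integers, and $z_t>z_{n+1}>z_{t+1}$ for some $t<n$. Put $e:=z_t-z_{n+1}$. The candidate $\nu'$ with the least coefficient of $\alpha_n$ is then $\kappa$, obtained by exchanging $z_t$ and $z_{n+1}$.

By the BGG theorem \cite[\S\S5.1, 5.2]{hum}, $L(\kappa)$ occurs in $M(\nu)$. It occurs in no $M(s_p\cdot\nu)$ with $p<n$, because $\kappa$ and $s_p\cdot\nu$ correspond to distinct permutations of equal length. So it occurs in $N$, with some multiplicity $d\geq 1$, and \eqref{rad} follows. For $n=2$, $\kappa$ is the only candidate, and the first alternative applies to $\kappa$ itself.
\end{proof}

We first show that $\mu$ is dominant on $\{i,j\}$. Suppose not. Since $\xi^{\{i,j\}}\neq\zeta$, lemma \ref{typeA} gives
$$U_\mu^{\{i,j\}}=1-X^{\mu_i}-d\,(XY)^e(1-X^{\mu_i-e}),\qquad\zeta^e\neq1.$$
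The branch of this polynomial is $\zeta\big(1+d(1-\zeta^e)Y^e/\mu_i+\cdots\big)$. Comparison with \eqref{first} gives $e=c$ and $d/\mu_i=-1/a$, which is absurd. By lemma \ref{dom}, $\mu_i=a$ and $\mu_j=c$.

We now prove that $\mu_k=\lambda_k$ for all $k$, by induction on the distance from $i$. Take a shortest path $i=1,\dots,n=k$, so that $\mu$ and $\lambda$ agree on $[n-1]$. If $\mu$ is dominant on $[n]$, lemma \ref{dom} for $[n]\cup\{j\}$ completes the step. We must therefore exclude both alternatives of lemma \ref{typeA} for $\nu=\mu$.

\smallskip
\emph{Suppose that \eqref{rad} holds.} Note that $e<\lambda_t\leq a$. Put $H_n:=U_\mu^{[n]}$ and
$$H_r:=U^{[r]}_{\lambda-e\alpha_{r+1}}-d\,(X_t\cdots X_r)^e\,U_\kappa^{[r]}\qquad(t\leq r<n).$$
Assume that $H_r$ vanishes on $\xi^{[r]}$ for some $r\geq\max(t,2)$, as it does for $r=n$. Then so does $H_r-U_\lambda^{[r]}$. By \eqref{two} and \eqref{rad}, this difference equals
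$$\Big(X_r^{\lambda_r}U^{[r-1]}_{\lambda-\lambda_r\alpha_r}+O(X_r^{\lambda_r+1})\Big)-\Big(d\,(X_t\cdots X_r)^eU_\kappa^{[r-1]}+O(X_r^{e+1})\Big).$$

The first label at which $\kappa$ differs from $\lambda$ is $\kappa_{t-1}=\lambda_{t-1}+e$, or $\kappa_1=a-e$ if $t=1$. By lemma \ref{nonzero}, $U_\kappa^{[r-1]}$ does not vanish on $\xi^{[r-1]}$, which rules out $e<\lambda_r$. So $\lambda_r\leq e<a$. Lemma \ref{nonzero} then applies also to $\lambda-\lambda_r\alpha_r$, which rules out $\lambda_r<e$. Hence $\lambda_r=e$, and in particular $r>t$. The coefficient of $X_r^e$ now shows that $H_{r-1}$ vanishes on $\xi^{[r-1]}$.

Descending in this way, we find that $t=1$ and $H_1(\zeta)=0$. But
$$H_1(\zeta)=1-\zeta^{a+e}-d\,\zeta^e(1-\zeta^{a-e})=(1+d)(1-\zeta^e)\neq0.$$

\smallskip
\emph{Suppose that $U_\mu^{[n]}=U_\lambda^{[n-1]}$.} Subtracting $U_\lambda^{[n]}$, we see that $U^{[n-1]}_{\lambda-\lambda_n\alpha_n}$ vanishes on $\xi^{[n-1]}$. By lemma \ref{nonzero} this forces $s=n+1$. So all labels on the path equal $a$, and $j\notin[n]$. By \eqref{flat},
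$$U_\lambda^{[n]}=U_\lambda^{[n-1]}\,Q,\qquad Q:=\prod_{p=1}^n\big(1-(X_p\cdots X_n)^a\big).$$
Put $G:=U^{[n]}_{\lambda-c\alpha_j}$. Lemma \ref{pole} with $J=[n]$ gives $FQ=-G$ at $X=\zeta$, and $F$ is a polynomial by lemma \ref{basic}(b).

Set $X=\zeta$, and give $X_2,\dots,X_{n-1}$ positive real values. Then $Q$ becomes a polynomial in $X_n^a$ with $n$ positive roots, counted with multiplicity. The variable $X_n$ occurs in $G$ with at most $n+1$ exponents: zero, and the sums of the last $1,2,\dots,n$ labels of $\lambda-c\alpha_j$ on the path. Two of these differ by $a+c$, so they are not all congruent modulo $a$.

Split $G$ according to the exponent of $X_n$ modulo $a$. Each part is divisible by $Q$ and has at most $n$ terms. By Descartes' rule of signs, applied to real and imaginary parts, each part is zero. Thus $G$ vanishes identically at $X=\zeta$. This is impossible, since its constant term there is $1-\zeta^{a+c}\neq0$. Case (b) is proved. \qed

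\subsection{}
Finally, let $\lambda$ be generic. Any neighbour of $i$ can now serve as $j$, with the same branch $\xi$, and always $c<a$.

\begin{lemma}\label{ranktwo}
We have $\mu_i=a$ and $\mu_j=c$.
\end{lemma}
\begin{proof}
We restrict to $\{i,j\}$, which is symmetrizable, and put $a':=\mu_i$. Choose a prime $\ell\geq7$ such that the $\ell$-adic valuations $u$ of $a$ and $v$ of $bc$ satisfy $u>v$. We use the following standard fact (cf.\ \cite{mann}).
\begin{itemize}
\item[($*$)] If a rational linear combination of at most six roots of unity is zero, then so is each subsum formed by the roots with a given $\ell$-primary part.
\end{itemize}
Indeed, the cyclotomic polynomial $\Phi_{\ell^r}$ stays irreducible after adjoining roots of unity of order prime to $\ell$, and its nonzero multiples of degree $<\ell^r$ have at least $\ell$ terms.

Let $X^pY^h$ occur in $U_\mu$, and put $n:=a'+bh-2p$. The Casimir condition \cite[proposition 9.8]{kac} reads
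\begin{equation}\label{cas}
n^2=(a'+bh)^2-\frac{4b}{b'}\,h(h-\mu_j).
\end{equation}
Since $L(\mu)$ is integrable for the $\mathfrak{sl}_2$ at $i$, the monomials belonging to $n$ and $-n$ have opposite coefficients.

Choose $\omega$ with $\omega^2=\zeta$ and $\omega^a=-1$, and put $w:=\omega^{bc}$. The $\ell$-primary part of $w$ has order at least $7$. Introduce new coordinates $x,y$ by $X=\zeta e^{2x}$ and $y=\omega^be^{bx}Y$. Up to a unit, $U_\mu$ becomes
$$P_\mu=2\sinh(a'x)+\sum_{h>0}m_hy^h\big(\omega^{n_h}e^{n_hx}-\omega^{-n_h}e^{-n_hx}\big).$$
Here $m_h,n_h\in\Z$, and $n_h$ satisfies \eqref{cas} whenever $m_h\neq0$.

Put $N:=a+bc$, $c':=c+b'a>2c$ and $N':=bc'-a$. The exponents of $Y$ in $U_\lambda$ are $0,c,c'$ and, if $bb'\geq2$, others that are at least $b'a+bb'c>3c$. So modulo $y^{3c+1}$,
$$P_\lambda\equiv2\sinh(ax)-y^c\big(we^{Nx}-w^{-1}e^{-Nx}\big)\pm y^{c'}\big(we^{N'x}-w^{-1}e^{-N'x}\big).$$
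To this order, the branch $x=x(y)$ involves only $y^c,y^{2c},y^{3c}$ and $y^{c'}$. Its coefficient of $y^c$ is $x_1:=(w-w^{-1})/2a$. If $c'<3c$, its coefficient of $y^{c'}$ is a rational multiple of $x_1$. We now substitute $x(y)$ into $P_\mu$.

\emph{Orders up to $c$.} For $0<h<c$ we get $m_h=0$ or $\omega^{n_h}=\pm1$. At order $c$ we get
$$(a'/a)(w-w^{-1})+m_c(\omega^{n_c}-\omega^{-n_c})=0.$$
We may change the signs of both $m_c$ and $n_c$. By ($*$) we can then assume that $m_c\,\omega^{\pm n_c}=-(a'/a)w^{\pm1}$ and $n_c\equiv bc\pmod{\ell^u}$.

We claim that for $k=2,3$,
\begin{equation}\label{cong}
m_{kc}\neq0\quad\Longrightarrow\quad n_{kc}\not\equiv\pm kbc\pmod{\ell^u}.
\end{equation}
By \eqref{cas}, $n_h^2-b^2h^2=q(h)$ for a quadratic polynomial $q$ with leading coefficient $-4b/b'$. If \eqref{cong} failed, then $q(0)$, $q(c)$ and $q(kc)$ would be integers divisible by $\ell^{u+v}$. But
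$$q(kc)-kq(c)+(k-1)q(0)=-4k(k-1)\,bc^2/b'$$
has valuation at most $2v<u+v$. This proves the claim.

\emph{Order $2c$.} The series $D:=P_\mu-(a'/a)P_\lambda$ also vanishes on the branch. Its coefficient of $y^{2c}$ gives
$$\frac{a'(n_c-N)}{2a^2}\,(w^2-w^{-2})=m_{2c}(\omega^{n_{2c}}-\omega^{-n_{2c}}).$$
By ($*$) and \eqref{cong}, $n_c=N$. Hence $D$ has no term in $y^c$, and either $m_{2c}=0$ or $\omega^{n_{2c}}=\pm1$.

\emph{Order $3c$.} The part of $D$ free of $y$ is $a'(a'^2-a^2)x^3/3+O(x^5)$. Apart from this part and the term $h=3c$, there are three possible contributions: from $h=2c$, from $h=3c-c'$ if $c'<3c$, and from the last term of $P_\lambda$ if $c'=3c$. Each is a rational multiple of $x_1$. So for some $\theta\in\mathbb Q$,
$$\frac{a'(a'^2-a^2)}{24a^3}\,(w-w^{-1})^3+\theta\,(w-w^{-1})+m_{3c}(\omega^{n_{3c}}-\omega^{-n_{3c}})=0.$$
By ($*$) and \eqref{cong}, the coefficient of $w^3$ is zero, so $a'=a$. Equation \eqref{cas} with $h=c$ and $n=N$ now gives $\mu_j=c$.
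\end{proof}

It remains to treat a vertex $k$ at distance at least $2$ from $i$. Choose a shortest path from $i$ to $k$, take $j$ to be its second vertex, and let $T$ be the rest of the path. Put $J:=\{i\}\cup T$ and $\lambda':=\lambda-c\alpha_j$. Since $i$ is not adjacent to $T$, numerators on $J$ are products of those on $\{i\}$ and on $T$. So $\xi^J=\zeta$, and lemma \ref{pole} gives
\begin{equation}\label{tail}
F|_{X=\zeta}\cdot U_\lambda^T=-(1-\zeta^{bc})\,U_\mu^T\,U_{\lambda'}^T.
\end{equation}
By lemma \ref{basic}(b) for $\{i,k\}$, all series here are power series in the variables of $T\setminus\{k\}$ with coefficients in $\C[X_k]$. We may therefore substitute for $X_k$ the branch $\xi'$ of $U_\lambda^T$ through a primitive $\lambda_k$-th root of unity $\zeta'$. The left side of \eqref{tail} then vanishes.

The factor $U_{\lambda'}^T$ does not vanish on $\xi'$. If $T=\{k\}$, this is because $\lambda_k\nmid A_{kj}c$. Otherwise it follows from lemma \ref{dom}, applied to the diagram $T$ with $k$ and its neighbour in the roles of $i$ and $j$.

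Hence $U_\mu^T$ vanishes on $\xi'$, and so $U_\mu^{\{k\}}(\zeta')=0$. By lemma \ref{basic}(a), $\mu_k$ is a positive integer. Together with lemma \ref{ranktwo} this shows that $\mu\in P^+$, and case (a) completes the proof of case (c). \qed

\end{document}
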